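# Exponential concentration of the hard-sphere gas on the whole regular lifespan of the Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider deterministic hard spheres on the torus in the Boltzmann–Grad limit. On every finite time interval on which the Boltzmann solution has a Gaussian bound, we prove that the empirical measure follows this solution except with probability exponentially small in the number of particles. The Boltzmann equation therefore holds for every initial law whose relative entropy with respect to the grand canonical law is $o(N)$. We also prove that deleting an arbitrary small fraction of the particles leaves most trajectories exactly unchanged. The proof restarts the short-time theory from the conditional intensity of the evolved gas. It uses no cumulant expansion and is independent of the Deng–Hani–Ma theorem.

## 1. Results

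Let $d\ge2$, $\Omega=\mathbb T^d\times\mathbb R^d$ and $\mu=\varepsilon^{1-d}$. A configuration is a finite subset of $\Omega$. It is *admissible* if its positions are at mutual distance greater than $\varepsilon$. Put
$$L=\sum_{n\ge0}\frac{\mu^n}{n!}\,dz_1\cdots dz_n,\qquad f_0^A=\prod_{z\in A}f_0(z).$$
The initial configuration $\eta$ has the grand canonical law
$$\mathbb P(d\eta)=\mathcal Z^{-1}\mathbf 1_{\rm admissible}\,f_0^\eta\,L(d\eta).$$
It evolves into $\eta_t$ by the flow of hard spheres of diameter $\varepsilon$. The empirical measure is $\pi_t=\mu^{-1}\sum_{z\in\eta_t}\delta_z$.

Let $S_t$ be free transport, and let $\mathcal Q(f)=\int(f'f_*'-ff_*)((v-v_*)\cdot\omega)_+\,d\omega\,dv_*$.

**Assumption.** The probability density $f_0$ is continuous and strictly positive. The Boltzmann equation $f(t)=S_tf_0+\int_0^tS_{t-s}\mathcal Q(f(s))\,ds$ has a solution on $[0,T]$ with
$$0\le f(t,x,v)\le Me^{-\beta|v|^2}.$$
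The positive constants $T,M,\beta$ are arbitrary.

An event holds *with exponential probability* (w.e.p.) if its probability is at least $1-e^{-c\mu}$ for some $c>0$ and all small $\varepsilon$. The constant $c$ may depend on all fixed parameters.

**Theorem A.** For every bounded continuous $\varphi$ and every $\delta>0$ there is $c>0$ such that, for small $\varepsilon$,
$$\mathbb P\Big(\sup_{t\le T}\Big|\pi_t(\varphi)-\int f(t)\varphi\Big|>\delta\Big)\le e^{-c\mu}.$$

The speed $\mu$ is optimal, since the empty configuration has probability at least $e^{-\mu}$.

**Theorem B.** For every $\gamma>0$ there are $\theta>0$ and an event $G$, holding w.e.p., with the following property. If $\eta,\tilde\eta\in G$ and $|\eta\triangle\tilde\eta|\le\theta\mu$, then the two systems have all but $\gamma\mu$ of their trajectories on $[0,T]$ in common. Moreover, w.e.p., deleting any set of at most $\theta\mu$ particles from $\eta$ changes at most $\gamma\mu$ trajectories.

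**Corollary C.** Let $\tilde{\mathbb P}$ be any family of initial laws with $\mathrm{Ent}(\tilde{\mathbb P}|\mathbb P)=o(\mu)$. Then $\pi_t(\varphi)\to\int f(t)\varphi$ in $\tilde{\mathbb P}$-probability, uniformly on $[0,T]$.

This covers the canonical ensemble, and $\mathbb P$ conditioned on any event of probability $e^{-o(\mu)}$. The event may depend on the whole future evolution.

### Previous results

Lanford [12] derived the Boltzmann equation for short times. Bodineau, Gallagher, Saint-Raymond and Simonella [2,3] obtained exponential moments and large deviations, also for short times. They point out in [2] that longer times require new ideas, because a macroscopic dynamical cluster is expected to form.

Deng, Hani and Ma [6,7] reached the whole regular lifespan. For grand canonical data they prove convergence of the first $|\log\varepsilon|$ correlation functions, with an $L^1$ error that is a power of $\varepsilon$. Later preprints treat tori of dimension $d\ge4$ [11] and short-range potentials [8,15]. Long-time central limit theorems are known at equilibrium [4] and away from it [16].

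To my knowledge, no bound exponential in $\mu$ was known beyond the short-time regime. Polynomial errors and central limit theorems do not imply Corollary C. Our proof also gives a new derivation of the long-time law of large numbers in every dimension. We do not identify the large deviation rate function, and we do not recover the $L^1$ rate of [6,7]. Unlike those papers, we need $f_0>0$.

### Idea of the proof

Remove a particle at time $t$ and run the flow backward. Typically only finitely many initial states change. This gives an explicit formula for the conditional intensity of a particle at time $t$, given all the others.

This intensity is very irregular. However, its integral over all states whose *future* motion passes through a given space-time cube of side $\varepsilon$ is controlled by $f(t)$, simultaneously for all cubes. Exceptional particles therefore hit ordinary ones at a bounded rate, whatever their own motion is. We never have to estimate recollisions inside large clusters.

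Time layers are used in [6], and the tree parametrization comes from [2]. We also use the Georgii–Nguyen–Zessin identity [14], velocity averaging [10], and an argument in the spirit of disagreement percolation [17]. One-sided notions of chaos appear in [5,9].

## 2. Tools

The *weight* of a configuration is $w(A)=\sum_{(x,v)\in A}(1+|v|^2)$. It is conserved by the flow. Two paths *touch* if they are at distance at most $\varepsilon$ at a common time. We often use *superposition*: two hard-sphere evolutions that do not touch form a hard-sphere evolution together.

The flow preserves Lebesgue measure. Almost everywhere it is well defined, with no grazing or simultaneous collisions and no collision at a prescribed time [1]. The same holds after finitely many insertions, deletions and time reversals at prescribed times. We ignore the exceptional null sets.

Admissibility passes to subsets. Hence, for $F\ge0$, with the sum taken over disjoint sets,
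$$\mathbb E\sum_{A_1,\dots,A_q\subset\eta}F\big(A_1,\dots,A_q,\eta\setminus\textstyle\bigcup A_i\big)\le\mathbb E\displaystyle\int F(A_1,\dots,A_q,\eta)\prod_if_0^{A_i}L(dA_i).\tag{1}$$

Let $\mathrm{Poi}$ be the Poisson law of intensity $\mu f_0$. Placing at most $2\mu$ points successively shows that admissibility has probability at least $e^{-C\varepsilon\mu}$. Thus
$$\mathbb P\le e^{C\varepsilon\mu}\,\mathrm{Poi}.\tag{2}$$
Poisson Chernoff bounds now give $\mathbb E\pi_0\rightharpoonup f_0$. They also show that w.e.p. $|\eta|\le2\mu$ and $w(\eta)\le C_0\mu$, and that for every $\gamma$ there is $\theta$ such that w.e.p.
$$w(X)\le\gamma\mu\quad\text{for all }X\subset\eta\text{ with }|X|\le\theta\mu.\tag{3}$$
For fixed $C$ we also have
$$\sum_{n\le\theta\mu}(C\mu)^n/n!\le e^{o_\theta(1)\mu},\qquad o_\theta(1)\to0\text{ as }\theta\to0.\tag{4}$$

### 2.1 Two probabilistic lemmas

**Lemma 1.** Let $F$ be bounded uniformly in $\varepsilon$, and let $G$ hold w.e.p. Suppose that $|F(\eta)-F(\tilde\eta)|\le\gamma$ whenever $\eta,\tilde\eta\in G$ and $|\eta\triangle\tilde\eta|\le\theta\mu$. Then $|F-\mathbb EF|\le3\gamma$ w.e.p., with constants depending only on those in the hypotheses.

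*Proof.* Assume $\theta<1$, and let $a$ be a median of $F$. The sets $E_1=G\cap\{F\le a\}$ and $E_2=G\cap\{F>a+\gamma\}$ are at distance greater than $\theta\mu$. By (2), $\mathrm{Poi}(E_1)\ge e^{-o(\mu)}$.

Realize $\mathrm{Poi}$ by the first $N$ terms of an i.i.d. sequence, and put $n=\lfloor(1-\theta/10)\mu\rfloor$. Except with exponentially small probability, $n\le N\le n+\theta\mu/4$. After restriction to this event, the projections of $E_1,E_2$ on the first $n$ coordinates have Hamming distance $r\ge\theta\mu/4$. By the bounded differences inequality [13], the product of their measures is at most $e^{-r^2/n}$. So $\mathrm{Poi}(E_2)$ and $\mathbb P(E_2)$ are exponentially small.

The lower tail is the same. Boundedness then gives $|\mathbb EF-a|\le\gamma+o(1)$. ∎

Let $\Lambda$ be a finite measure and let $A_1,\dots,A_q$ be hidden points of its space. A *search* makes a bounded number of queries. Each query is a set $E$, chosen as a function of the previous answers. It costs $\Lambda(E)$ and reveals the hidden points in $E$.

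**Lemma 2.** The inputs for which all $q$ points are revealed at total cost at most $a$ have $\Lambda^{\otimes q}$-measure at most $a^q$.

*Proof.* Use induction on the number of queries. If the first costs $\rho\le a$, the measure is at most $\sum_j\binom qj\rho^j(a-\rho)^{q-j}=a^q$. ∎

### 2.2 Volume estimates

For a family $Z$ of continuous paths on subintervals of $[0,T+1]$, put $\|Z\|=\sum(1+\text{length})$. Their graphs are covered by $C\|Z\|/\varepsilon$ space-time cubes of side $\varepsilon$. If $x(\cdot)$ has bounded speed and $s_0\in[0,T+1]$, it follows that
$$\big|\{y:\ x(\cdot)+y\text{ touches }Z\}\big|\le C\|Z\|/\mu,\tag{5}$$
$$\big|\{|u|\le1:\ x(s)+(s-s_0)u\text{ touches }Z\text{ at a time with }|s-s_0|\ge h\}\big|\le C_h\|Z\|/\mu.\tag{6}$$
Indeed, each cube confines $y$ or $u$ to a set of measure $O(\varepsilon^d)$. The map $(x,v)\mapsto(x+(s-s_0)u,v+u)$ is the *boost about* $s_0$. It preserves the dynamics and Lebesgue measure.

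Fix $t$ and a finite set of times $\mathcal G\subset[0,T+1]$. A *block* $B$ is a finite set of states, each labelled by a time in $\mathcal G\cap[0,t]$. Its backward evolution starts each particle at its label and runs down to time $0$. A particle that would overlap a running one at its starting time is discarded. Define two families of paths.

- $\mathcal P^-(B)$ consists of the paths in the backward evolutions of all subsets of $B$.
- To form $\mathcal P^+(B)$, take any subset of the states labelled $t$ and run it forward, deleting each particle at a chosen time in $\mathcal G$. Keep these paths, and those obtained by running any subset of the final states backward to time $t$.

These families increase with $B$ and are covariant under translations and boosts. Their cardinalities are bounded in terms of $|B|$ and $|\mathcal G|$. Their speeds are at most $w(B)^{1/2}$.

A *$\pm$merge* joins two disjoint sets whose families $\mathcal P^\pm$ touch. A block is *$\pm$linked* if it can be built from singletons by $\pm$merges. Merging as long as possible splits any block into $\pm$linked components. By superposition, a block is $\pm$linked exactly when it cannot be split into two nonempty parts whose families $\mathcal P^\pm$ do not touch.

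**Lemma 3.** Fix the size $n$ of a block, its labels, and a bound on its speeds.

(a) Fix the velocities and one position. The other positions for which the block can be built from singletons by merges of either sign have measure at most $C\mu^{1-n}$.

(b) Consider blocks containing disjoint $+$linked sets $C_1,C_2$ whose families $\mathcal P^+$ touch. Suppose that every $-$linked component meets $C_1\cup C_2$, and that some component meets both. These blocks have measure $o(\mu^{1-n})$.

*Proof.* There are boundedly many merging schemes. At each merge, the earlier constraints are invariant under translation of either part. So (5) gives a factor $C/\mu$, which proves (a).

For (b), first build $C_1$ and $C_2$. Then perform the merges that build the $-$linked components, on the sets already formed, skipping redundant merges. This takes $n-1$ merges in all. At one of them, sets $B_1\supset C_1$ and $B_2\supset C_2$ are joined. They touch at a time $\le t$, and also at a time $s_0\ge t$.

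Average over translations of $B_2$ and boosts with $|u|\le1$. The case $s_0\le t+h$ contributes $C(h+\varepsilon)/\mu$. Otherwise, locate $s_0$ within $\varepsilon$, in $O(1/\varepsilon)$ ways, and boost about that time. The translation is confined to a set of measure $O(\varepsilon^d)$, and (6) applies to the earlier touch. This contributes $C_h/\mu^2$. Let $\varepsilon\to0$ and then $h\to0$. ∎

### 2.3 Collision trees

A set $A$ is *connected on* $[t,t+h]$ if, when it evolves alone from time $t$, its collision graph on that interval is connected. It is then $+$linked whenever $t+h\in\mathcal G$. Let $L_n^h$ be the restriction of $L$ to connected sets of size $n$.

A *tree parameter* $p$ consists of a tree on $\{1,\dots,n\}$ with ordered edges, one position $y$, the velocities $V$ at time $t$, ordered collision times $\sigma$ in $[t,t+h]$, and impact vectors $\omega$. Let $z_i^\varepsilon(s;p)$, for $\varepsilon\ge0$, be the motion with just these collisions. Summing over trees, put
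$$m_n(dp)=\frac1{n!}\prod_{\text{edges}}((v_i-v_j)\cdot\omega_{ij})_+\,dy\,dV\,d\sigma\,d\omega,$$
where each factor uses the incoming velocities. By the usual change of variables [2, §III.B], the connected sets with exactly $n-1$ collisions correspond to a subset of the parameters, on which $\mu^{-1}L_n^h=m_n$.

For fixed impact vectors, the velocities after any number of collisions are an orthogonal transform of $V$. We may therefore use them as coordinates.

**Lemma 4.** Let $h\le1$.

(a) For fixed $n,K$, the connected sets with $w\le K$ and more than $n-1$ collisions have $L_n^h$-measure $o(\mu)$.

(b) For $\alpha>0$ and $\varphi\ge0$,
$$\int e^{-\alpha w}\sum_i\varphi(z_i^0(t+h))\,dm_n\le C_\alpha^nh^{n-1}\int\varphi\,e^{-\alpha|v|^2/2}\,dz.$$

(c) Let $a_\varepsilon\to a$ weak-$*$ in $L^\infty(\Omega)$, with a common bounded velocity support. Let $\psi_\varepsilon(p)\to\psi(p)$ pointwise, and boundedly for bounded $V$. Then
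$$\int\psi_\varepsilon\prod_ia_\varepsilon(z_i^\varepsilon(t))\,dm_n\to\int\psi\prod_ia(z_i^0(t))\,dm_n.$$

*Proof.* (a) The first collision closing a cycle occurs in a subset whose earlier collisions form a tree. The remaining merges each cost $C/\mu$. So it suffices to show that, for almost every $p$ and small $\varepsilon$, no two final flights of the tree collide in bounded time.

The final flights of $i$ and $j$ are joined by a chain of flights with velocities $u_0,\dots,u_k$, through collisions at times $s_1,\dots,s_k$. Then
$$x_i(s)-x_j(s)=\sum_{l=1}^k(s-s_l)(u_{l-1}-u_l)+O(\varepsilon)\pmod{\mathbb Z^d}.$$
If $k=1$, the particles can meet again only by going around the torus. In the limit this forces $u_0-u_1$ to be parallel to a lattice vector, which is a null condition.

If $k\ge2$, assume $s_1>s_k$. Then $u_0$ and $u_1$ are determined by the data of the collision at $s_1$, and are almost always distinct. The velocity $u_k$ is an independent coordinate. So the $u_l$ are almost never collinear. Projecting orthogonally to $u_0-u_k$ shows that a meeting at $\varepsilon=0$ confines the collision times to countably many hyperplanes.

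(b) Use the final velocities and the final position of $i$ as coordinates, and sum over edges from last to first. The choice of an edge and the integral over its impact vector give at most $Cn^{3/2}w^{1/2}$. The times give $h^{n-1}/(n-1)!$, and the sum over $i$ with the prefactor gives $1/(n-1)!$. Finally, $w^{(n-1)/2}e^{-\alpha w/2}\le(C_\alpha n)^{(n-1)/2}$. Stirling's formula concludes.

(c) We show by induction on the tree that $U_\varepsilon(p)=\prod_ia_\varepsilon(z_i^\varepsilon(t;p))$ converges weak-$*$ to its expected limit. Write $p=(y,\varsigma)$. The claim is unaffected by coordinate changes $y\mapsto y+b(\varsigma)+\varepsilon b'(\varsigma)$ with $b,b'$ continuous.

Delete the last edge, which has time $\sigma$, position $x$ and impact vector $\omega$. In each subtree, choose the position coordinate so that the colliding flight is $y+s\,u(\varsigma)$. Then
$$U_\varepsilon=U^1_\varepsilon(x-\sigma u^1(\varsigma^1),\varsigma^1)\;U^2_\varepsilon(x+\varepsilon\omega-\sigma u^2(\varsigma^2),\varsigma^2).$$
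The ordering constraints can be put into the $L^1$ test function, and product test functions are dense. It therefore suffices to prove strong $L^2$ convergence of
$$r_\varepsilon(\sigma,x)=\int U_\varepsilon^1(x-\sigma u^1(\varsigma),\varsigma)\,\phi(\varsigma)\,d\varsigma$$
for bounded compactly supported $\phi$. Each spatial Fourier coefficient converges, by induction. For the frequency $k\ne0$, use $u^1\cdot k/|k|$ as a coordinate. Plancherel's theorem in $\sigma$ and Cauchy–Schwarz give
$$\int|\hat r_\varepsilon(\sigma,k)|^2d\sigma\le\frac C{|k|}\int_{\operatorname{supp}\phi}|\hat U^1_\varepsilon(k,\varsigma)|^2d\varsigma.$$
The high frequencies are thus uniformly small. ∎

## 3. Inserting and removing particles at time $t$

A time step $\tau$ will be fixed in §3.3. Given $t\le T$, let $0=t_0<\dots<t_J=t$ be the multiples of $\tau$ below $t$, followed by $t$. The intervals $[t_\ell,t_{\ell+1}]$ are the *layers*. A *cluster* of an interval is a connected component of the collision graph on it. We identify particles with their initial states when this causes no confusion.

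### 3.1 Histories

A *history* $H$ is a finite set of initial states, each with an *exit time* in $\{t_1,\dots,t_J\}$ (or equal to $0$ if $t=0$). It evolves by the hard-sphere flow, and each particle is deleted at its exit time. Until then the particle is *alive*. The states at the exit times form a block, called the *outputs*. The map from initial states to outputs is injective and preserves Lebesgue measure and weight.

A history $H\subset\eta$ is *real* if each cluster of $\eta$ in each layer is either entirely alive or entirely not alive in that layer. Its paths are then the true paths. We order histories by inclusion and by exit times. Let $\mathrm{Anc}(X)$ be the smallest real history in which the particles of $X$ have exit time $t$.

A *probe* is either the removal of a particle $j$ from $\eta_t$, or the admissible insertion of a state $z$ into $\eta_t$. Let $H$ be real, and for a removal assume $H\supset\mathrm{Anc}(j)$. The *modified paths* of $H$ are the backward evolution of its outputs with $j$ removed or $z$ added. The *paths of $H$* are its true paths up to the exit times, together with its modified paths.

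Call $H$ a *certificate* if no modified path touches a true path at a time when the latter is not alive in $H$. By superposition, the backward evolution of the whole modified configuration then differs from the original one only inside $H$. The modified initial states form a history $H'$, which is a certificate for the inverse probe.

A probe is *$K$-tame* if it has a certificate with $w(H),w(H')\le K$. Define
$$\lambda^K(z|\eta_t)=f_0^{H'}/f_0^H$$
if the insertion of $z$ is $K$-tame, and $\lambda^K=0$ otherwise. By Liouville's theorem, this ratio is the density of the law of $\eta_t$ at $\eta_t\cup\{z\}$, divided by its density at $\eta_t$. Since $f_0$ is continuous and positive, $\lambda^K\le C_K$. Also, $\lambda^K$ vanishes for $|v|^2>K$.

A set $R$ of removals, or of insertions, is *$K$-free* if its members are $K$-tame with pairwise disjoint certificates, and paths of different certificates do not touch. The modifications then superpose. Consequently, $R\subset\eta_t$ is $K$-free for removal exactly when it is $K$-free for insertion into $\eta_t\setminus R$, and the density ratios multiply. Writing $\lambda^K_R=\prod_{z\in R}\lambda^K(z|\eta_t)$, we obtain
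$$\mathbb E\sum_{R\subset\eta_t\ K\text{-free}}F(R,\eta_t\setminus R)=\mathbb E\int\mathbf 1_{R\ K\text{-free}}\;F(R,\eta_t)\,\lambda_R^K\,L(dR).\tag{7}$$

### 3.2 Exploring a probe

Start from $H_0=\mathrm{Anc}(j)$ for a removal and $H_0=\emptyset$ for an insertion. Given $H_k$, run its modified paths backward until they first touch a true path $i$ that is not alive. Let $H_{k+1}$ be the smallest real history containing $H_k$ in which $i$ is alive throughout the layer of this touch. If there is no touch, put $H_{k+1}=H_k$.

Down to the touch, the modified paths agree with the backward evolution of the whole modified configuration. So the touch times decrease. Induction on $k$ also gives the following two facts.

**(E1)** Every certificate contains every $H_k$, because the touched particle must be alive in it. For a $K$-tame probe, the exploration stops within $KJ$ steps, at the smallest certificate. Freeness can be tested on smallest certificates.

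**(E2)** Let $H\supset H_k$ be real. Suppose that its outputs, together with any inserted states, split into two parts whose families $\mathcal P^-$ do not touch. Then $H_k$ lies in the part containing the probe. Indeed, the true and the modified evolutions both split, so neither a touch nor a true collision leads to the other part. In particular, the outputs of $H_k$, together with $z$ for an insertion, are $-$linked.

### 3.3 The induction

Put $\kappa=\beta/4$. Partition $[t,t+h]\times\mathbb T^d$ into boxes with sides between $\varepsilon/2$ and $\varepsilon$, called *cubes*. A set $A$ *meets* a cube if one of its particles passes through it when $A$ evolves alone from time $t$. A cube is *near* a path $x(\cdot)$ if it contains a point $(s,y)$ with $|y-x(s)|\le\varepsilon$. Define the random measure
$$\Lambda_n(dA)=e^{\kappa w(A)}\lambda^K_A\,L_n^h(dA).$$
By Lemma 3(a), its mass is always at most $C_{K,n}\mu$.

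We shall propagate four statements.

**(A$_t$) Small clusters.** For every $\gamma$ there is $K$ such that w.e.p., in each layer of $[0,t]$, at most $\gamma\mu$ particles lie in clusters larger than $K$.

**(B$_t$) Stability.** The first assertion of Theorem B holds on $[0,t]$.

**(C$_t$) Removability.** For all $\gamma,m,\mathcal G$ there is $K$ such that the following holds w.e.p. There is $Y\subset\eta_t$ with $|Y|\le\gamma\mu$ such that every $+$linked subset of $\eta_t\setminus Y$ of size at most $m$ is $K$-free.

**(D$_t$) Hitting bound with constant $C_*$.** For all $K,n$ and $0<h\le1$, the following holds w.e.p. The mass of $\Lambda_n$ is at most $C_*^nh^{n-1}\mu$. Moreover, let $W\ge1$, and take any family of at most $W$ paths on subintervals of $[t,t+h]$ whose speeds sum to at most $W$ at each time. Then
$$\sum_{Q\text{ near one of the paths}}\Lambda_n(A\text{ meets }Q)\le(C_*h)^nW.\tag{8}$$

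The paths in (8) may depend on $\eta$ in any way, and $C_*$ does not depend on $K$.

Proposition 10, applied with $M'=M$, supplies a constant $C_*$ depending only on $d,\beta,M$. With this constant, and $C_\beta$ from Lemma 4(b), choose $\tau\le1$ so that $T/\tau$ is an integer and
$$C_*\tau\le\min(1/2,\kappa/100),\qquad Me^\beta C_\beta\tau\le1/2.\tag{9}$$

## 4. Small sets are rarely touched

In this section we assume (A$_t$).

**Lemma 5.** For every $\gamma$ there are $\theta,K$ such that the following hold w.e.p.

- If $|X|\le\theta\mu$, then $w(\mathrm{Anc}(X))\le\gamma\mu$. In particular, $X$ has weight at most $\gamma\mu$ at time $t$.
- If $|X|\le\theta\mu$, at most $\gamma\mu$ particles $i$ have $\mathrm{Anc}(i)\cap X\ne\emptyset$.
- At most $\gamma\mu$ particles $i$ have $w(\mathrm{Anc}(i))>K$.

*Proof.* In one layer, the clusters meeting $X$ contain at most $K'|X|+\gamma'\mu$ particles, where $\gamma'$ is arbitrary and $K'=K'(\gamma')$. Iterating backward and using (3) gives the first assertion. Iterating forward gives the second.

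For the third, let $X$ consist of the particles that have initial speed greater than $K'$ or lie in some cluster larger than $K'$. It is small if $K'$ is large. If $\mathrm{Anc}(i)$ avoids $X$, its weight is at most $(K')^J(1+K'^2)$. ∎

Call an absolutely continuous probability law on $\Omega$ *$(R,h)$-spread* if it is the law of
$$(x+(t-s_0)u,\ v+u).$$
Here $s_0\in[t+h,t+1]$ is fixed, $(x,v)$ is any random state with $|v|\le R$, and $u$ is independent and uniform in the unit ball. When $|\eta|\le2\mu$, such an insertion is inadmissible with probability $O(\mu\varepsilon^d)=O(\varepsilon)$. We discard these insertions.

Below, $\nu$ is either a deterministic spread law of insertions or the measure $\mu^{-1}\sum_j\delta_j$ on removals. All constants are uniform over $(R,h)$-spread laws.

A *$\theta$-obstacle* is a history $O\subset\eta$ with $|O|\le\theta\mu$ and $w(O)\le C_0\mu$, together with a subset of its outputs. Let $Z(O)$ consist of the forward paths of $O$ and the backward evolution of that subset. Conservation of energy and Cauchy–Schwarz give
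$$\|Z(O)\|\le C\sqrt\theta\,\mu,\tag{10}$$
however many collisions these paths undergo.

**Lemma 6.** For all $k,\gamma$ there are $\theta,K$ such that w.e.p.:

1. $\nu\{w(H_k)>K\}\le\gamma$;
2. $\nu\{H_k\cap X\ne\emptyset\}\le\gamma$ for every $X\subset\eta$ with $|X|\le\theta\mu$;
3. $\nu\{\text{the paths of }H_k\text{ touch }Z(O)\}\le\gamma$ for every $\theta$-obstacle $O$.

*Proof.* For $k=0$, assertions 1 and 2 follow from Lemma 5.

*Assertions 1 and 2 imply assertion 3 at the same step.* Take $K,\theta_0$ from assertions 1 and 2. Let $q=\lfloor\theta_0\mu/(2K)\rfloor$ and $\theta\le\theta_0/2$. Suppose that the measure in assertion 3 exceeds $3\gamma$ for some $O$.

Choose $q$ probes successively. Require each history $H_k$ to have weight at most $K$, to touch $Z(O)$, and to be disjoint from $O$ and from the previous histories. At each choice the available measure is at least $\gamma$. So these $q$-tuples have $\nu^{\otimes q}$-measure at least $\gamma^q$.

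We bound the expectation of this measure, summed over $O$, by (1). Fix the initial states, exit times and chosen outputs of $O$. This fixes $Z(O)$. For each probe, change variables from its history to its outputs, which are linked by (E2). For a removal, use Lemma 3(a), and apply (5) to the common translation. For an insertion, boost all outputs by the variable $u$ of the spread law, and use Lemma 3(a) and (6). In both cases, (10) bounds the integral for one probe by $C\sqrt\theta$, with $C$ independent of $\theta$.

Integration over $O$ costs $e^{o_\theta(1)\mu}$, by (4). Markov's inequality bounds the probability by
$$e^{o_\theta(1)\mu}(C\sqrt\theta/\gamma)^q,$$
which is exponentially small when $\theta$ is small.

*Assertion 3 at step $k$ implies assertions 1 and 2 at step $k+1$.* The newly touched particle $i$ belongs to a set $X'$ only if the paths of $H_k$ touch the obstacle $\mathrm{Anc}(X')$. By Lemma 5, this has small $\nu$-measure for every small $X'$. Moreover, $H_{k+1}\subset H_k\cup\mathrm{Anc}(i)$. Apply this to $X'=\{i:\mathrm{Anc}(i)\cap X\neq\emptyset\}$ and to $X'=\{i:w(\mathrm{Anc}(i))>K'\}$. Both sets are small by Lemma 5. ∎

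**Lemma 7.** Assume also (B$_t$). For all $K,\gamma$ and each spread law $\nu$, there are $\theta$ and an event $G$, holding w.e.p., with the following property. If $\eta,\tilde\eta\in G$ and $|\eta\triangle\tilde\eta|\le\theta\mu$, then
$$\nu\{z:\lambda^K(z|\eta_t)\ne\lambda^K(z|\tilde\eta_t)\}\le\gamma,$$
and the numbers of particles that are not $K$-tame differ by at most $\gamma\mu$.

*Proof.* Call a particle *changed* if its trajectory does not occur in the other system. By (B$_t$), few particles are changed. By Lemma 6, for all probes outside a set of small measure, $H_{KJ+1}$ contains no changed particle in either system.

For such a probe the two explorations coincide up to that step. Indeed, a particle touched in either system is present with the same path in the other, and so are its ancestors. By (E1), this part of the exploration determines both tameness and $\lambda^K$. ∎

We record a consequence. Lebesgue measure on a bounded velocity range is dominated by a multiple of a spread law. So, by Lemmas 1 and 7, $\int\varphi\lambda^K$ concentrates around its mean for bounded $\varphi$. By (7), $\mathbb E\lambda^K$ is the density of the $K$-tame part of $\mathbb E\pi_t$. Hence every sequence $\varepsilon\to0$ has a subsequence along which, for every integer $K$,
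$$\lambda^K(\cdot|\eta_t)\to g_K\quad\text{weak-}*\text{ in probability},\tag{11}$$
where $g_K$ is deterministic and is bounded by any weak limit of $\mathbb E\pi_t$ along that subsequence.

## 5. Most particles can be removed

In this section we assume (A$_t$) and (B$_t$). We also assume (C) and (D) at the earlier times $t_0,\dots,t_{J-1}$, with the constant $C_*$ of (9).

**Proposition 8.** For every $\gamma$ there is $K$ such that w.e.p. at most $\gamma\mu$ particles of $\eta_t$ are not $K$-tame.

*Proof.* By Lemmas 1 and 7, it suffices to bound the expected number. We prove the following claim by downward induction on $\ell$.

*For every $\gamma$ there is $k$ such that, for small $\varepsilon$, the expected number of particles whose exploration has more than $k$ touches after time $t_\ell$ is at most $\gamma\mu$.*

The case $\ell=J$ is trivial. The case $\ell=0$, with Lemma 6, proves the proposition.

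Assume the claim for $\ell+1$, with $k$ touches. Let $\Sigma$ be the history reached after all touches later than $t_{\ell+1}$. Discarding an expected number $O(\gamma\mu)$ of probes, we may assume $w(\Sigma)\le K$, by Lemma 6. Let $B$ be the set of states at time $t_\ell$ of the particles of $\Sigma$ alive after $t_\ell$.

Suppose that at least $r$ further touches occur in $[t_\ell,t_{\ell+1}]$. The first $r$ add distinct clusters $U_1,\dots,U_r$ of this layer, disjoint from $B$. The set $B\cup U_1\cup\dots\cup U_r$ is $+$linked at time $t_\ell$, and so is $B$. This is the argument of (E2), restricted to times after $t_\ell$.

Fix $r$. By Lemma 6, after discarding $\gamma\mu$ more probes, this set has size at most some $m$. Apply (C$_{t_\ell}$) with this $m$, and with $Y$ so small that $H_{k+r}$ meets $Y$ for at most $\gamma\mu$ probes. For the remaining probes, $B\cup U_1\cup\dots\cup U_r$ is $K'$-free at time $t_\ell$, for some $K'$ depending on $r$.

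Remove $U_1,\dots,U_r$ at time $t_\ell$ by (7), and call the remaining configuration $\xi$. By freeness, the history $\mathrm{Anc}(B)$ relative to time $t_\ell$ is unchanged. Its weight is at most $K$. By (1) and Lemma 3(a), the expected number of $+$linked subsets of $\eta_{t_\ell}$ with such an ancestry is at most $C_K\mu$. Choosing their exit times and the probe changes only $C_K$.

Fix these data, and suppose that $\xi$ satisfies (D$_{t_\ell}$) for $K'$ and all $n\le m$. Search for the hidden sets $U_i$, with $\Lambda=\sum_{n\le m}\Lambda_n$, as follows. Run the exploration backward through the layer, using only $B$ and the sets already revealed. As soon as a cube is near a modified path, query the sets meeting it. Each $U_i$ is revealed no later than the moment it is touched. The search therefore reproduces the true exploration until the $r$-th touch.

If $W-1<\sum w(U_i)\le W$, the cost is at most $2C_*\tau(K+W)$, by (8). By Lemma 2, the integral over the unordered collection $\{U_i\}$ in (7) is at most
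$$\sum_{W\ge1}e^{-\kappa(W-1)}\frac{(2C_*\tau(K+W))^r}{r!}\le C_K\Big(\frac{4C_*\tau}\kappa\Big)^r\le C_K2^{-r}.$$
Here we used $x^r/r!\le(2/\kappa)^re^{\kappa x/2}$ and (9). Configurations $\xi$ violating (D$_{t_\ell}$) contribute $o(1)$: their probability is exponentially small, and the integrand is polynomially bounded in $1/\varepsilon$.

The expected number of remaining probes is thus at most $C_K2^{-r}\mu+o(1)$. The constant $C_K$ does not depend on $r$ or $K'$. Taking $r$ large proves the claim. ∎

**Proposition 9.** Statement (C$_t$) holds.

*Proof.* Take $K$ from Proposition 8. Call a set *bad* if it is $+$linked, has at most $m$ members, all $K$-tame, and is not $K$-free. Its history is the union of the smallest certificates of its members.

Write a minimal bad set as $C_1\cup C_2$, using its last merge. Both parts are $K$-free. So a certificate from $C_1$ intersects or touches one from $C_2$. By (E2), the outputs of the history satisfy the hypothesis of Lemma 3(b). Hence the histories that can arise in this way have total $f_0^HL(dH)$-measure $o(\mu)$.

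Fix $\sigma>0$ and $q=\lceil\sigma\mu\rceil$. By (1), the probability of $q$ disjoint such histories is at most $(o(\mu))^q/q!$, which is exponentially small. So w.e.p. the union $X$ of a maximal disjoint family has size at most $\sigma mK\mu$.

Every bad set contains a particle whose smallest certificate meets $X$. By Lemma 6, there are few such particles if $\sigma$ is small. Let $Y$ consist of them and of the particles that are not $K$-tame. ∎

## 6. The hitting bound

**Proposition 10.** Assume (A$_t$), (B$_t$) and
$$\limsup_{\varepsilon\to0}\mathbb E\pi_t(\varphi)\le M'\int\varphi\,e^{-\beta|v|^2/2}dz\tag{12}$$
for all bounded continuous $\varphi\ge0$. Then (D$_t$) holds, with a constant depending only on $d,\beta,M'$.

*Proof.* Fix $K,n,h$. For any translate $Q$ of a cube, put
$$F_Q(\eta)=\frac{\Lambda_n(A\text{ meets }Q)}{\mu\varepsilon^d}.$$
Lemma 3(a) and translation invariance give $F_Q\le C_{K,n}$. Fix $0<h'<h/2$. We first show that w.e.p.
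$$F_Q\le C_1^nh^{n-1}\quad\text{for all cubes starting at a time }s_0\ge t+h',\tag{13}$$
where $C_1$ depends only on $d,\beta,M'$.

*Step 1: concentration.* Restrict $\mu^{-1}\varepsilon^{-d}L_n^h$ to the sets that meet $Q$ and have speeds at most $\sqrt K$ at time $t$. A boost about $s_0$ with $|u|\le1$ moves the points of $Q$ by at most $\varepsilon$. So this measure is dominated by each such boost of the analogous measure for an enlarged cube and speed bound. The latter measure has bounded mass.

Averaging over $u$ shows that every one-particle marginal is dominated by a bounded multiple of a $(\sqrt K+1,h')$-spread law. By Lemmas 7 and 1, for every $\gamma$,
$$|F_Q-\mathbb EF_Q|\le\gamma\quad\text{w.e.p., with constants uniform in }Q.\tag{14}$$

*Step 2: continuity of the mean.* Let $\eta^y$ be the translate of $\eta$ by $-y$. Its law $\mathbb P^y$ is the grand canonical law for $f_0(\cdot+y)$. Tameness is covariant under translations, and $\log f_0$ is uniformly continuous for bounded velocities. Hence
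$$F_{Q+y}(\eta)=F_Q(\eta^y)+o_y(1)$$
uniformly as $y\to0$.

The grand canonical law for $\min(f_0,f_0(\cdot+y))$ is at most $e^{(o_y(1)+C\varepsilon)\mu}$ times each of $\mathbb P$ and $\mathbb P^y$. For small $y$, (14) therefore shows that under this one law $F_Q$ concentrates near both $\mathbb EF_Q$ and $\mathbb EF_{Q+y}$. So there is $\delta>0$ such that, for small $\varepsilon$ and all the cubes in question,
$$|\mathbb EF_{Q+y}-\mathbb EF_Q|\le3\gamma\qquad(|y|\le\delta).$$

*Step 3: the averaged mean.* Let $(s_0,x_0)$ be a corner of $Q$. For fixed $A$, the set of $y$ for which $A$ meets $Q+y$ has measure at most $Cw(A)\varepsilon^d$. If this happens with $|y|\le\delta$, some particle is within $2\delta$ of $x_0$ at time $s_0$.

Choose a continuous $\chi\ge\delta^{-d}\mathbf 1_{|x|\le2\delta}$ with $\int\chi\le C$. The average of $F_{Q+y}$ over $|y|\le\delta$ is at most
$$\frac C\mu\int w\,e^{\kappa w}\sum_i\chi(x_i(s_0)-x_0)\,\lambda_A^K\,L_n^h(dA).$$
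Take any sequence of cubes with $\varepsilon\to0$. Pass to a subsequence along which $(s_0,x_0)$ converges and (11) holds. By Lemma 4(a),(c), the upper limit of the expectation is bounded by the corresponding $m_n$-integral, with $g_K$ in place of $\lambda^K$.

By (12), $g_K\le M'e^{-\beta|v|^2/2}$. Integrate $\chi$ over the common translation, and apply Lemma 4(b). The result is at most $\frac12C_1^nh^{n-1}$, independently of $K$ and $\delta$.

Choose $\gamma$ small. Since there are only polynomially many cubes, (14) gives (13).

*Step 4: conclusion.* Summing (13) over the last time slab bounds the mass of $\Lambda_n$. The paths in (8) are near at most $ChW/\varepsilon$ cubes. At most $C(h'+\varepsilon)W/\varepsilon$ of these start before $t+h'$. Since $\mu\varepsilon^{d-1}=1$, the sum in (8) is at most
$$C(C_1h)^nW+C_{K,n}(h'+\varepsilon)W.$$
Choose $h'$ small in terms of $K,n,h$. ∎

## 7. One more layer

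**Proposition 11.** Let $t<T$ be a multiple of $\tau$. If (A$_t$)–(D$_t$) hold, with $C_*$ as in (9), then (A$_{t+\tau}$) and (B$_{t+\tau}$) hold.

*Proof.* Here "connected" refers to $[t,t+\tau]$. Fix $b>0$, and choose $m$ with
$$\kappa^{-1}\sum_{n>m}C_*^n\tau^{n-1}\le b/8.\tag{15}$$

*Step 1: sampling.* We claim that there is $K$ such that, for every sufficiently small $\sigma>0$ and $q=\lfloor\sigma\mu\rfloor$, the following holds w.e.p. Every family of disjoint connected subsets of $\eta_t$, of sizes at most $2m$ and total weight at least $b\mu$, satisfies
$$\sum_{\substack{(A_1,\dots,A_q)\text{ distinct members}\\ A_1\cup\dots\cup A_q\ K\text{-free}}}\ \prod_iw(A_i)\ge(b\mu/2)^q.\tag{16}$$

Indeed, by (C$_t$) and Lemma 5, the members that are not $K$-free have total weight at most $b\mu/4$. Choose among the others successively. The smallest certificates of the particles already chosen, with their modified paths, form a $2\sigma mK$-obstacle, by superposition. By Lemma 6, few tame particles have smallest certificates that intersect or touch it. By Lemma 5, the members containing those particles have weight at most $b\mu/4$ if $\sigma$ is small. This proves (16).

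*Step 2: large connected sets.* Consider a disjoint family of connected sets with sizes in $(m,2m]$ and total weight at least $b\mu$. Bound the sum in (16) by the sum over all disjoint tuples of such sets with $K$-free union. By (7), (D$_t$), (15) and $w\le e^{\kappa w}/\kappa$, its expectation is at most
$$(b\mu/8)^q+(C_{K,m}\mu)^qe^{-c\mu}.\tag{17}$$
The second term accounts for failure of (D$_t$), and $c$ does not depend on $\sigma$. For small $\sigma$, Markov's inequality shows that w.e.p. no such family exists.

*Step 3: comparing two evolutions.* Let $S\subset\eta_t$ with $|S|\le\theta\mu$. By Lemma 5 we may assume $w(S)\le b\mu$. Run $\eta_t$ and $\eta_t\setminus S$ side by side, and declare $S$ *infected*.

Uninfected particles will have identical paths in the two systems. Group them into clusters according to their collisions since time $t$. There are two rules.

- If an uninfected cluster collides with an infected particle in either system, it becomes infected. Call it a *hit cluster*.
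- If two uninfected clusters merge into one of size greater than $m$, that cluster becomes infected.

By Step 2, the second rule infects weight less than $b\mu$. We claim that w.e.p., for every $S$, the hit clusters also have total weight less than $b\mu$.

Otherwise, stop when their weight first reaches $b\mu$. They are disjoint, connected, and of size at most $m$, so (16) applies. Remove the sampled clusters $A_1,\dots,A_q$ by (7), and call the remaining configuration $\xi$. It contains $S$.

Given $\xi$ and $S$, search for the $A_i$ as follows. Simulate the infection using $\xi$ and the sets revealed so far. As soon as a cube is near an infected path in either system, query the sets meeting it. A hit cluster has no collision with the outside before it is hit. Its presence or absence therefore does not affect the infection before that moment, and by that moment it has been revealed. By induction over the collisions, the search reproduces the true infection and finds every $A_i$.

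Before the stopping time, the infected weight is at most $3b\mu$ in each system. Apply (8) with $W=6b\mu$. For the measure $\kappa^{-1}\sum_{n\le m}\Lambda_n$, the search costs at most
$$12C_*\tau b\mu/\kappa\le b\mu/8.$$
By Lemma 2, we again obtain the bound (17), now multiplied by the number of choices of $S$. On $|\xi|\le2\mu$ this number is $e^{o_\theta(1)\mu}$. Comparing with (16), the probability is at most
$$e^{o_\theta(1)\mu}\big(4^{-q}+(2C_{K,m}/b)^qe^{-c\mu}\big),$$
apart from the exponentially unlikely events already excluded. Choose $\sigma$ small, and then $\theta$ small. This proves the claim.

*Step 4: conclusion.* W.e.p., at most $3b\mu$ particles are infected, for every $S$. Taking $S=\emptyset$ gives (A$_{t+\tau}$).

For (B$_{t+\tau}$), use (B$_t$) to ensure $|\eta_t\triangle\tilde\eta_t|\le\theta\mu$. Then compare both systems with the evolution of $\eta_t\cap\tilde\eta_t$, using Step 3. ∎

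## 8. Identification of the limit

**Proposition 12.** Let $t<T$ be a multiple of $\tau$. Assume (A)–(D) at all multiples of $\tau$ up to $t$, with $C_*$ as in (9), and assume $\mathbb E\pi_t\rightharpoonup f(t)$. Then $\mathbb E\pi_s\rightharpoonup f(s)$ for all $s\in[t,t+\tau]$.

*Proof.* Proposition 11 gives (A$_s$) and (B$_s$) for these $s$. Proposition 9 then gives (C$_s$). The measures $\mathbb E\pi_s$ are tight by conservation of energy, and their masses tend to $1$.

*An upper bound.* Let $[s,s+h]\subset[t,t+\tau]$, and suppose that $\mathbb E\pi_s$ converges to a density $g(s)$ along a subsequence. For bounded continuous $\varphi\ge0$, we claim that the clusters of $[s,s+h]$ satisfy
$$\limsup\frac1\mu\mathbb E\sum_{|A|=n}\sum_{i\in A}\varphi(z_i(s+h))\le\int\prod_ig(s,z_i^0(s))\sum_i\varphi(z_i^0(s+h))\,dm_n.\tag{18}$$
Indeed, the clusters meeting the set $Y$ of (C$_s$) contribute at most $n\gamma\|\varphi\|_\infty$. The others are bounded by (7), (11) and Lemma 4(a),(c).

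We may sum (18) over $n$, because these clusters lie inside the clusters controlled by (A$_{t+\tau}$). Starting at $s=t$, Lemma 4(b) and (9) give (12) throughout the layer, with some $M'\ge M$. Thus (D$_s$) holds throughout the layer, with a possibly larger constant.

*A short time step.* Extract a subsequence along which $\mathbb E\pi_s\rightharpoonup g(s)$ on a countable dense set containing $t$ and any prescribed time. Let $s$ and $s+h$ belong to this set, with $h$ small. For a cluster $A$ of $[s,s+h]$, put
$$\psi(A)=\sum_{i\in A}\big[\varphi(z_i(s+h))-\varphi(x_i(s)+hv_i(s),v_i(s))\big].$$
We compute the limit of $\mu^{-1}\mathbb E\sum_A\psi(A)$. Singletons contribute zero. By (18) and Lemma 4(b), clusters of size at least three contribute $O(h^2)\|\varphi\|_\infty$.

By (C$_s$) and (7), pairs contribute, up to an error that vanishes as $K\to\infty$,
$$\frac1\mu\mathbb E\int\psi(A)\,\lambda_A^K\,\mathbf 1_{A\ K\text{-free}}\,\mathbf 1_{A\text{ does not touch the evolution of }\eta_s\text{ on }[s,s+h]}\,L_2^h(dA).$$
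Dropping the first indicator costs $o(1)$, by (1), (E2) and Lemma 3(b), with $C_1,C_2$ the two inserted states. Dropping the second costs $O(h^2)\|\varphi\|_\infty$, uniformly in $K$. This follows from (8) with $n=2$, applied to all paths of $\eta_s$, with $W=C_0\mu$.

For almost every two-particle parameter and small $\varepsilon$, the prescribed collision is the only one. So Lemma 4(c) and (11) identify the limit as $\int\psi\,g_K\otimes g_K\,dm_2$. Now $g_K\le g(s)$, and $\int g_K\to1$ by Proposition 8. Hence $g_K\to g(s)$ in $L^1$. Since $\varphi$ is arbitrary,
$$\Big\|g(s+h)-S_hg(s)-\int_0^hS_{h-r}\mathcal Q(S_rg(s))\,dr\Big\|_{L^1}\le Ch^2.\tag{19}$$

*The equation.* For nonnegative $g,\tilde g\le M'e^{-\beta|v|^2/2}$, put $\delta=\|g-\tilde g\|_{L^1}$. Splitting into small and large velocities gives
$$\|\mathcal Q(g)-\mathcal Q(\tilde g)\|_{L^1}\le C\|(1+|v|)(g-\tilde g)\|_{L^1}\le C\delta(1+|\log\delta|).\tag{20}$$
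By (19), $s\mapsto S_{-s}g(s)$ extends to a Lipschitz map into $L^1$. Summing (19) over fine partitions and using (20) shows that $g$ is a mild solution with $g(t)=f(t)$. Osgood's lemma and (20) give $g=f$. Thus every subsequential limit equals $f(s)$. ∎

## 9. Proofs of the main results

Statements (A$_0$) and (B$_0$) are trivial, and $\mathbb E\pi_0\rightharpoonup f_0$. Let $t<T$ be a multiple of $\tau$. Suppose that (A$_t$), (B$_t$) and $\mathbb E\pi_t\rightharpoonup f(t)$ hold, and that (C) and (D) hold at the earlier multiples of $\tau$.

Proposition 9 gives (C$_t$). Since the limit is $f(t)$, condition (12) holds with $M'=M$. So Proposition 10 gives (D$_t$) with the *same* constant $C_*$ as at the earlier steps. Propositions 11 and 12 advance the hypotheses to $t+\tau$. After $T/\tau$ steps we have (B$_T$), and $\mathbb E\pi_t\rightharpoonup f(t)$ for all $t\le T$.

**Proof of Theorem B.** The first assertion is (B$_T$). For the second, (1) and (4) give
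$$\mathbb P(\eta\setminus S\notin G\text{ for some }S\text{ with }|S|\le\theta\mu)\le e^{o_\theta(1)\mu}\,\mathbb P(G^c).$$
This is exponentially small after decreasing $\theta$. ∎

**Proof of Theorem A.** For fixed $t$, apply Lemma 1 and (B$_T$) to $\pi_t(\varphi)$, truncated at $\pm2\|\varphi\|_\infty$. This gives exponential concentration around $\int f(t)\varphi$.

To obtain uniformity in time, divide each layer into intervals of length $h$. By (18) and Lemma 4(b), the expected number of particles colliding in one interval is at most $Ch\mu$. By (B$_T$) and Lemma 1, this number is at most $(C+1)h\mu$ w.e.p. The other particles move freely, and at most $C_0\mu/R^2$ of them have speed above $R$. Choosing $R$ large and then $h$ small makes the oscillation of $\pi_t(\varphi)$ on each interval small. Since $t\mapsto\int f(t)\varphi$ is continuous, a finite union bound concludes. ∎

**Proof of Corollary C.** Let $E$ be the event in Theorem A. The entropy inequality gives
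$$\tilde{\mathbb P}(E)\le\frac{\mathrm{Ent}(\tilde{\mathbb P}|\mathbb P)+\log2}{\log(1/\mathbb P(E))}\le\frac{o(\mu)}{c\mu}\longrightarrow0.\qquad∎$$
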